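# Calabi–Yau realization spaces of $n_3$-configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n_3$-configuration has $n$ points and $n$ lines, with three points on each line and three lines through each point. A degree count suggests that its realization space should be an open subset of a Calabi–Yau variety of dimension $n-8$. Sink confirmed this for four configurations with $n=10$. We prove it for almost all $n_3$-configurations as $n\to\infty$, and more precisely for every configuration whose incidence graph is an expander with no two short cycles close together. These realization spaces are therefore irreducible and not uniruled. The proof bounds the dimensions of jet schemes by constructing the configuration in a random order.

## 1. Introduction

**Definition 1.1.** An *$n_3$-configuration* $S$ is a set $L$ of $n$ three-element subsets of $[n]=\{1,\dots,n\}$, called *lines*, such that each point lies on three lines and two lines share at most one point. A *strong realization* of $S$ is an $n$-tuple of distinct points of $\mathbb P^2$ whose collinear triples are exactly the members of $L$. The *realization space* $\mathcal R(S)$ is the variety of strong realizations modulo $\mathrm{PGL}_3$. Unless we say otherwise, the ground field is $\mathbb C$.

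The configurations of Fano, Pappus and Desargues are examples. Each line imposes the vanishing of one determinant, so the expected dimension of $\mathcal R(S)$ is $n-8$. The multidegrees of these determinants add up to $(3,\dots,3)$, which is the anticanonical class of $(\mathbb P^2)^n$. Sink [Si] proposed on this basis that $\mathcal R(S)$ should have a Calabi–Yau compactification.

**Definition 1.2.** A *Calabi–Yau variety* is an irreducible normal projective variety $W$ with Gorenstein canonical singularities, such that $\omega_W\cong\mathcal O_W$ and $H^i(W,\mathcal O_W)=0$ for $0<i<\dim W$.

Sink showed that four of the ten $10_3$-configurations give K3 surfaces. The other six have rational or empty realization spaces. Isham, Kaplan, Kimport, Lawrence, Peilen and Weinreich [IKK+] then determined the birational types of all incidence varieties on at most ten points. Their Question 4.1 asks which classes of larger configurations have realization spaces with special structure, and it singles out the Calabi–Yau prediction. Both papers treat the configurations one at a time by computer algebra. We prove that the prediction is almost always correct.

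**Theorem 1.3.** *Among the $n_3$-configurations $S$ on $[n]$, the proportion for which $\mathcal R(S)$ is a dense open subset of a Calabi–Yau variety of dimension $n-8$ tends to $1$ as $n\to\infty$.*

This follows from a deterministic criterion.

**Definition 1.4.** The *Levi graph* $G$ of $S$ has the points and lines as vertices and the incidences as edges. It is cubic and bipartite, with girth at least $6$. Write $\partial A$ for the set of edges leaving a vertex set $A$. We call $G$ an *$h$-expander* if $|\partial A|\ge h\min(|A|,2n-|A|)$ for all $A$. We call $G$ *$r$-tangle-free* if each ball of radius $r$ contains at most one cycle.

**Theorem 1.5.** *For every $h>0$ there is an $r$ with the following property. Suppose the Levi graph of an $n_3$-configuration $S$ is an $r$-tangle-free $h$-expander. Then the moduli scheme $W(S)$ of stable weak realizations (Definition 2.1) is a Calabi–Yau variety of dimension $n-8$, and $\mathcal R(S)$ is a dense open subset of it.*

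**Corollary 1.6.** *For these configurations, and hence for almost all $n_3$-configurations:*

1. *the realization scheme is nonempty, reduced and irreducible, of dimension $n-8$;*
2. *$\mathcal R(S)$ is not uniruled, so the general realization has no rational parametrization;*
3. *$\#\mathcal R(S)(\mathbb F_q)$ is not a quasipolynomial in $q$.*

Neither hypothesis of Theorem 1.5 can be omitted, even for large $n$; see Section 4.4.

The degree count alone is far from a proof. The determinants never form a complete intersection in $(\mathbb P^2)^n$, since the collinear $n$-tuples already have dimension $n+2$. Where they do form one, adjunction gives a top-degree form that may have poles on a resolution. One must therefore control the singularities along all the stable degenerations of $S$.

Earlier general results concern either the nondegenerate locus or a larger ambient space. Roy [Ro] showed that the scheme of strong realizations of a connected $n_3$-configuration is a local complete intersection with square-zero nilradical, and left its reducedness open. Varieties defined by one bilinear equation for each edge of a graph are known to have rational singularities when the underlying vector space is large relative to the vertex degrees [AA, Kap, To]. That excludes the present case.

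### 1.1. Proof outline

By a theorem of Mustață [Mu], we can prove that the singularities are rational by bounding the dimension of the space of realizations over $\mathbb C[t]/(t^m)$. As in Steinitz's classical construction (see [Gr]), we place the points and lines one at a time, each incident to at most two earlier ones.

Suppose some points agree modulo $t^j$. A line joining two of them is not uniquely determined, which raises the dimension. A new point that must agree with them has less freedom, which lowers it. In the interior of a large cluster of such points, the two effects cancel. We construct a random order for which the net saving is on average proportional to the boundary of the cluster in $G$. The same distribution works for all clusters at all scales $j$.

No order accounts for the last incidence. We handle it inside a subgraph of logarithmic size, chosen where the realization is least degenerate. Finally, Teleman's quantization theorem and a Koszul complex compute the cohomology of $W(S)$. They also show that a general point of $W(S)$ has no unwanted collinearity.

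### 1.2. Road map

Section 2 reduces Theorem 1.5 to a statement about singularities. Section 3 constructs the random order. Section 4 counts jets, completes the proofs, and gives examples where the conclusion fails. Section 5 lists open questions. The appendix proves a lemma about expanders.

## 2. Reduction to rational singularities

Until the proof of Theorem 1.5 is complete, $G$ is an $r$-tangle-free $h$-expander, with $r$ sufficiently large in terms of $h$. Since $G$ is connected and has more than one cycle, we have $2n>r$, so $n$ is large too. A connected induced subgraph $A$ with at most $r$ vertices has cycle rank $b\le1$, and

$$|\partial A|=|A|+2-2b. \tag{1}$$

### 2.1. Stable weak realizations

Give every point weight $1$, except that the first point has weight $2$ if $3\mid n$. The total weight is then prime to $3$, so stability and semistability agree for the corresponding linearization of $(\mathbb P^2)^n$. A tuple is stable when each point of the plane carries less than $1/3$ of the weight and each line carries less than $2/3$. Let $\Omega$ be the stable locus.

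The stabilizer of a tuple in $\mathrm{GL}_3$ is the unit group of an algebra, so it is connected. Hence $\mathrm{PGL}_3$ acts freely on $\Omega$. The quotient $Y=\Omega/\mathrm{PGL}_3$ is smooth and projective of dimension $2n-8$, and $\Omega\to Y$ is a principal bundle.

For a triple $T\subset[n]$, let $D_T$ be the divisor of the corresponding determinant, on either $(\mathbb P^2)^n$ or $Y$. For $J\subseteq L$, put $D_J=\sum_{\ell\in J}D_\ell$. Then $\omega_Y\cong\mathcal O(-D_L)$.

**Definition 2.1.** Let $W=W(S)$ be the scheme $\bigcap_{\ell\in L}D_\ell\subset Y$. Let $X\subset\Omega\times(\mathbb P^{2*})^L$ be the scheme of tuples $(x_v)$, indexed by the vertices of $G$, with $x_u\cdot x_v=0$ for every edge $uv$.

For $n=10$, this quotient was considered in [Si]. Strong realizations are stable, so $\mathcal R(S)$ is open in $W$. The following proposition is proved in Section 4.

**Proposition 2.2.** *The scheme $X$ is normal with rational singularities, and all its components have dimension $n$. The locus where two points of some line coincide has dimension less than $n$.*

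In the rest of this section we deduce Theorem 1.5 from it.

**Lemma 2.3.** *The scheme $W$ is a complete intersection of codimension $n$ in $Y$. It is normal with Gorenstein canonical singularities, and $\omega_W\cong\mathcal O_W$.*

*Proof.* Let $\widetilde W\subset\Omega$ be the preimage of $W$. The projection $\pi:X\to\widetilde W$ is proper and surjective. So $\dim\widetilde W\le n$, and the $n$ determinants form a complete intersection. The map $\pi$ is an isomorphism where the points of each line are distinct, so it is birational.

The Koszul complex of the $3n$ incidences resolves $\mathcal O_X$. It is a tensor product of one complex for each line $\ell$. The direct image of that factor along the corresponding $\mathbb P^{2*}$ is the determinant $\mathcal O(-D_\ell)\to\mathcal O$. Thus $R\pi_*\mathcal O_X=\mathcal O_{\widetilde W}$.

It follows that $\widetilde W$, and hence $W$, is normal with rational singularities. Adjunction gives $\omega_W\cong\mathcal O_W$. Rational Gorenstein singularities are canonical [KM, Corollary 5.24]. ∎

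### 2.2. Cohomology

We use the quantization theorem in the following form ([Te]; [HL, Theorem 3.29]). Let a reductive group act on a smooth polarized projective variety. Each Kempf–Ness stratum of the unstable locus has a one-parameter subgroup $\lambda$ and a $\lambda$-fixed locus. Let $\eta$ be the $\lambda$-weight there of the determinant of the conormal bundle of the stratum. If an equivariant line bundle has weight less than $\eta$ on the fixed locus of every stratum, then restriction to the semistable locus is an isomorphism on invariant cohomology. With these signs, the polarization has negative weight.

**Lemma 2.4.** *Let $|J|\le n/2$, let $T$ be a triple, and let $\mathcal L=\mathcal O(eD_T-D_J)$ with $e\in\{-1,0,1\}$. Then $H^i(Y,\mathcal L)=H^i((\mathbb P^2)^n,\mathcal L)^{\mathrm{SL}_3}$ for all $i$.*

*Proof.* Fix a stratum. Let $\lambda$ have weights $\lambda_1\ge\lambda_2\ge\lambda_3$ on $\mathbb C^3$, and put $\alpha_j=\lambda_j-\lambda_{j+1}$ for $j=1,2$. At a fixed tuple, let $\Pi_j$ be the set of $i$ for which $\lambda$ has weight at least $\lambda_j$ on the $i$-th tautological line. That weight equals

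$$\sum_j\alpha_j\left(1_{\Pi_j}(i)-j/3\right).$$

Instability says that the weighted sum of these numbers is positive. This gives

$$\sum_j\alpha_j|\Pi_j|\ge(\alpha_1+\alpha_2)(n/3-1).$$

The normal space to the stratum is the negative-weight part of the tangent space, modulo the negative-weight part of $\mathfrak{sl}_3$. So

$$\eta=\sum_j\alpha_j\big((3-j)|\Pi_j|-2\big).$$

Put $k_{j\ell}=|\ell\cap\Pi_j|$. The bundle $\mathcal O(-D_J)$ has weight $\sum_j\alpha_j\sum_{\ell\in J}(k_{j\ell}-j)$. Subtracting this from $\eta$ leaves $\sum_j\alpha_j(s_j-2)$, where

$$s_j=\frac j3\sum_{\ell\in J}(3-k_{j\ell})+\frac{3-j}3\sum_{\ell\notin J}k_{j\ell}\ \ge\ \frac13|\partial(\Pi_j\cup J)|\ \ge\ \frac h6|\Pi_j|.$$

For large $n$ the difference exceeds $2(\alpha_1+\alpha_2)$. Twisting by $\pm D_T$ changes the weight by at most $2(\alpha_1+\alpha_2)$, so the quantization theorem applies. ∎

Recall that a line bundle on $(\mathbb P^2)^n$ has no cohomology if its degree on some factor is $-1$ or $-2$.

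**Lemma 2.5.** *We have $H^i(W,\mathcal O_W)=\mathbb C$ for $i=0$ and $i=n-8$. All the other groups vanish.*

*Proof.* The Koszul resolution of $\mathcal O_W$ has terms $\bigoplus_{|J|=j}\mathcal O_Y(-D_J)$. If $0<|J|\le n/2$, then some point lies on one or two lines of $J$, because $G$ is connected. By Lemma 2.4, the corresponding term has no cohomology.

Serre duality on $Y$ exchanges $J$ and $L\smallsetminus J$. So the only contributions come from $J=\varnothing$, in degree $0$, and from $J=L$, in degree $(2n-8)-n$. Each is one-dimensional. ∎

Thus $W$ is nonempty and connected. By Lemma 2.3, it is a Calabi–Yau variety of dimension $n-8$.

**Lemma 2.6.** *If $T$ is a triple not in $L$, then $W\not\subset D_T$.*

*Proof.* It suffices to show that no nonzero section of $\mathcal O_Y(D_T)$ vanishes on $W$. By the Koszul resolution, this holds if

$$H^{|J|-1}(Y,\mathcal O(D_T-D_J))=0\qquad\text{for all }J\ne\varnothing.$$

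Suppose first that $|J|\le n/2$ and this group is nonzero. By Lemma 2.4, each point outside $T$ lies on $0$ or $3$ lines of $J$, and each point of $T$ lies on at most one. Let $A$ consist of $J$ and the points lying on three lines of $J$. Then $|A|\le n$ and $|\partial A|\le3$, so $|A|\le3/h$. Applying (1) to the components of $A$ shows that $A$ is a single vertex. This forces $J=\{T\}$, a contradiction.

Now let $|J|>n/2$, and put $J'=L\smallsetminus J$. The group is dual to

$$H^{n-7+|J'|}(Y,\mathcal O(-D_T-D_{J'})).$$

This bundle has degree at most $-3$ on no more than $|J'|+1$ factors. By Lemma 2.4, its cohomology vanishes above degree $2|J'|+2$, which is less than $n-7+|J'|$. ∎

Since $W$ is irreducible, its general point has no collinear triples outside $L$. In particular, its $n$ points are distinct. Hence $\mathcal R(S)$ is dense in $W$, and Proposition 2.2 implies Theorem 1.5.

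## 3. Construction orders

This section is purely combinatorial.

**Definition 3.1.** Let $U$ be a connected set of vertices. A *construction order* is a total order on the vertices in which $U$ comes last and every vertex outside $U$ has a later neighbor. For $v\notin U$, let $i(v)\le2$ be its number of earlier neighbors.

Let $\Pi$ consist only of points or only of lines, with $2\le|\Pi|\le3n/4$. Let $\Gamma$ be the subgraph induced by $\Pi$ and all vertices with at least two neighbors in $\Pi$. We call $\Pi$ a *cluster* if $\Gamma$ is connected. If $v_0$ is the first member of $\Pi$ in a construction order, the *gain* of $\Pi$ is

$$g(\Pi)=\sum_{v\in\Pi\smallsetminus U,\ v\ne v_0}(2-i(v))\ -\ \#\{w\notin U: w\text{ has two earlier neighbors in }\Pi\}.$$

Write $U^+$ for the set of vertices within distance $2$ of $U$.

**Proposition 3.2.** *There are positive constants $c,C,R$, depending only on $h$, with the following property. For every connected $U$ with $|U|\ge R$, there is a random construction order such that every cluster satisfies*

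$$\mathbb E\,g(\Pi)\ge c|\Pi|-C|\Pi\cap U^+|.$$

We need two standard facts about expanders [HLW]. Let $P$ be the transition matrix of the lazy random walk, which stays in place with probability $1/2$. By Cheeger's inequality, its spectral gap is at least $\gamma=h^2/36$. Hence

$$\left|P^s(u,v)-\tfrac1{2n}\right|\le(1-\gamma)^s. \tag{2}$$

Also, deleting the rows and columns of a vertex set $Z$ leaves a matrix of norm at most $1-\gamma|Z|/2n$. So a walk of $s$ steps from a uniform starting vertex avoids $Z$ with probability at most $(1-\gamma|Z|/2n)^s$.

*Proof of Proposition 3.2.* Choose $\varepsilon$ small in terms of $h$, and then $R\ge3$ with $e^{-\gamma\varepsilon R/3}\le\varepsilon$. We may assume that $r$ is large compared with $R/\varepsilon$.

*Step 1: an edge coloring.* Call a cycle *short* if it has length at most $2R+1$. The neighborhoods of radius $r/5$ of the short cycles are disjoint and nonadjacent, and each contains just one cycle. Color the edges of each short cycle in the pattern

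$$1,2,3,1,2,3,\ 2,3,\ \dots,\ 2,3,$$

so that a hexagon receives $1,2,3,1,2,3$. Every color occurs at least twice. If a color occurs exactly twice, its two edges are separated by at least two edges on both sides. Extend this to a proper $3$-edge-coloring of each neighborhood.

Choose $\rho$ uniformly from $\{1,\dots,\lfloor r/5\rfloor\}$. Keep these colors on the edges with both ends within distance $\rho$ of a short cycle. On all other edges use a fixed proper $3$-edge-coloring of $G$, which exists by Kőnig's theorem.

A vertex is *flawed* if two of its edges have the same color. Flawed vertices are at distance exactly $\rho$ from the short cycles. So a given vertex is within distance $R+1$ of a flawed one with probability at most $(2R+3)/\lfloor r/5\rfloor\le\varepsilon$.

Select one color uniformly, and let $\Phi$ be the graph formed by the other two. The *partner* of an unflawed vertex is its neighbor along the selected color.

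*Step 2: the order.* Independently, let $B$ be the set visited by a lazy walk of $\lfloor\varepsilon n\rfloor$ steps from a uniform vertex. It contains a given vertex with probability at most $\varepsilon$. It misses a given set of $R$ vertices with probability at most $\varepsilon$. If it misses $U$, replace it by the empty set. Then $B\cup U$ is connected.

A *segment* is a component of $\Phi\smallsetminus(B\cup U)$ that is a path with fewer than $2R$ vertices, none of them flawed. Each end of a segment has a neighbor in $B\cup U$. List the vertices as follows:

1. those lying neither in a segment nor in $B\cup U$, by decreasing distance from the union of $B\cup U$ and the segments;
2. the segments, in uniformly random order, each traversed in an independent random direction;
3. the vertices of $B\smallsetminus U$, by decreasing distance from $U$ within $B\cup U$;
4. the vertices of $U$.

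This is a construction order.

*Step 3: regular vertices.* Call $v$ *regular* if it is an interior vertex of a segment and its partner lies in a different segment. This does not depend on the order or directions of the segments. We claim that a vertex $v$ at distance at least $2$ from $U$ is regular with probability at least $1-10\varepsilon$.

Suppose no flawed vertex lies within distance $R+1$ of $v$. Follow $\Phi$ for $R$ steps in both directions from $v$, and likewise from its partner. No vertex is repeated, since a repetition would give a short cycle using the selected color at most once. If $B$ meets $U$ and all four paths, and avoids $v$ and its neighbors, then $v$ is regular. This proves the claim.

We also have the following property.

(∗) *If $u,w$ are adjacent regular vertices of one segment, their partners lie in different segments.*

Otherwise there would be a short cycle with exactly two edges of the selected color, separated by the single edge $uw$.

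*Step 4: the expected gain.* Fix a cluster $\Pi$. Let $n_j$ be the number of vertices with exactly $j$ neighbors in $\Pi$. Then

$$|\partial\Gamma|=n_1+n_2=3|\Pi|-n_2-3n_3.$$

At least $n/4$ vertices lie outside $\Gamma$, so $|\partial\Gamma|\ge h|\Pi|/3$. The expected number $\iota$ of irregular vertices of $\Gamma$ satisfies

$$\iota=O(\varepsilon|\Pi|+|\Pi\cap U^+|),$$

with an absolute implied constant.

A regular vertex has $i(v)=1$ or $2$ with equal probability. Suppose a regular vertex has exactly two neighbors in $\Pi$. Both can precede it only if one of them is its partner, which happens for two of the three choices of color. Both then precede it with probability $1/4$.

Let $q$ be the probability that $v_0\notin U$ and $i(v_0)=2$. The preceding observations give

$$\mathbb E\,g(\Pi)\ \ge\ \frac{|\Pi|}2-(1-q)-\frac{n_2}6-\frac{n_3}2-O(\iota)\ =\ \frac{|\partial\Gamma|}6-1+q-O(\iota). \tag{3}$$

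If $|\partial\Gamma|\ge7$, this is at least $|\partial\Gamma|/42-O(\iota)$.

*Step 5: small boundaries.* If $|\partial\Gamma|\le6$, the size of $\Gamma$ is bounded in terms of $h$. By (1), $\Gamma$ is a path on three vertices, a star on four vertices, or a hexagon. The boundary sizes are $5$, $6$ and $6$. Assume that all vertices of $\Gamma$ are regular, which fails with probability at most $\iota$.

Suppose $\Gamma$ is a path and neither edge has the selected color. Then $\Gamma$ lies in one segment, and $i(v_0)=2$ with probability $1/2$.

In every other case, $\Pi$ meets exactly two segments $\sigma,\sigma'$. We can name them so that each member of $\Pi\cap\sigma$ is adjacent in $\sigma$ to a vertex of $\Gamma$ whose partner lies in $\sigma'$. For the path and the star, $\sigma$ is the segment containing the center. The hexagon splits into two paths on three vertices, and $\sigma$ contains the one whose middle vertex is in $\Pi$.

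Let $u$ be the first member of $\Pi\cap\sigma$. By (∗), its partner lies in a third segment $\sigma''$. With probability $1/6$ the three segments occur in the order $\sigma'',\sigma,\sigma'$, and then $v_0=u$ and $i(u)=2$.

Up to an error $O(\iota)$, we obtain $q\ge1/6$ for the star and the hexagon. For the path we obtain $q\ge\frac13\cdot\frac12+\frac23\cdot\frac16=\frac5{18}$. So in all cases (3) gives

$$\mathbb E\,g(\Pi)\ge\frac{|\partial\Gamma|}{45}-O(\iota)\ge\frac h{135}|\Pi|-O(\varepsilon|\Pi|+|\Pi\cap U^+|).$$

Taking $\varepsilon$ small enough finishes the proof. ∎

## 4. Counting jets

Put $\mathfrak o=\mathbb C[[t]]$ and $\mathfrak o_m=\mathfrak o/(t^m)$. We regard sets of $\mathfrak o_m$-points as constructible sets over $\mathbb C$.

### 4.1. Two tools

**Theorem 4.1** ([Mu, Theorem 0.1 and Proposition 1.4]). *A local complete intersection $Z$ of pure dimension $k$ is normal with rational singularities if and only if, for every $m\ge1$, the points of $Z(\mathfrak o_m)$ lying over the singular locus have dimension less than $km$.*

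Mustață states this for varieties. The inequalities for $m=1,2$ force $Z$ to be normal, so his theorem applies to each connected component.

The next lemma is a standard semicontinuity argument.

**Lemma 4.2.** *Let $f_1,\dots,f_N\in\mathfrak o[y_1,\dots,y_a]$. Let $Z$ be the scheme defined by their reductions modulo $t$, and let $z\in Z(\mathbb C)$. The solutions of $f=0$ in $\mathfrak o_m^a$ lying over $z$ have dimension at most that of the fiber of $Z(\mathfrak o_m)$ over $z$.*

*Proof.* Consider the family over the $s$-line defined by $y(0)=z$ and $f(st,y(t))\equiv0\pmod{t^m}$. The two sets are its fibers at $s=1$ and $s=0$. As $b\to0$, the action $(s,y(t))\mapsto(bs,y(bt))$ contracts the family to $(0,z)$. Now apply upper semicontinuity of fiber dimension. ∎

### 4.2. The last incidence

**Definition 4.3.** An *anchor* is a connected proper subset $U$ of the vertices that contains six disjoint cycles $C_j,C_j'$, for $j=1,2,3$, with two properties. Exactly one edge of $G$ joins $C_j$ to $C_j'$, and no edge joins cycles with different indices.

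**Lemma 4.4.** *For every set $Z$ of at most $(\log n)^4$ vertices, there is an anchor $U$ disjoint from $Z$ with $\frac14\log_2n\le|U|=O_h(\log n)$.*

The proof is in the appendix.

Given two points, or two lines, $x_u,x_{u'}$ over $\mathfrak o_m$, let $\nu(u,u')$ be the largest $j\le m$ such that they agree modulo $t^j$.

**Proposition 4.5.** *Let $U$ be an anchor, let $a=2|U|$, and let $N$ be the number of edges meeting $U$. Fix $x_v$ over $\mathfrak o_m$ for all $v\notin U$, and fix an integer $d\ge0$. Let $\Sigma$ be the set of $(x_v)_{v\in U}$ that satisfy these $N$ incidences and have $\nu(u,u')\le d$ whenever $u,u'$ are distinct neighbors of a vertex of $U$. Then*

$$\dim\Sigma\le(a-N)m+O(|U|^2d),$$

*with an absolute implied constant. If $d=0$, the elements of $\Sigma$ whose $N\times a$ Jacobian has rank less than $N$ modulo $t$ form a set of dimension less than $(a-N)m$.*

The proof uses the correspondence between tangent vectors at a singular realization and circulations on the graph, which also appears in [Ro].

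*Proof.* Put $\Delta=|U|d$. Below, $O(\Delta)$ denotes a quantity bounded in absolute value by an absolute multiple of $\Delta$. We may assume $m>d$, since otherwise the bound is trivial.

Work in standard affine charts, so that each $x_v$ has a specified coordinate equal to $1$. Take an element of $\Sigma$ and lift all its coordinates, and the fixed ones, to $\mathfrak o$. Write the other elements as $x_v+\delta_v$. Here $\delta_v$ vanishes in the specified coordinate, and $\delta_v=0$ for $v\notin U$.

*Step 1: coordinates.* For $v\in U$, the three linear forms $x_u\cdot\delta_v$, with $u$ adjacent to $v$, satisfy a relation

$$\sum_u c_{vu}\,x_u\cdot\delta_v=0.$$

Up to sign, $c_{vu}$ is the determinant of the other two forms. Its valuation is the value of $\nu$ on the other two neighbors, so it lies in $[0,d]$.

Choose an edge $e_0$ leaving $U$, and a spanning tree of $U$ rooted at the end of $e_0$. Define $s_v\in\mathbb C((t))^\times$ by setting $s_v=1$ at the root and requiring $s_uc_{uv}=s_vc_{vu}$ on tree edges. Each $s_v$ has valuation $O(\Delta)$. Put

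$$\varphi_{vu}=s_vc_{vu}\,x_u\cdot\delta_v,\qquad\text{so that}\qquad\sum_u\varphi_{vu}=0.$$

For each edge $e=uv$ meeting $U$, choose an end $v\in U$. Put $\lambda_e=s_vc_{vu}$ and

$$F_e=\lambda_e\,(x_u+\delta_u)\cdot(x_v+\delta_v).$$

The linear part of $F_e$ is

$$z_e=\begin{cases}\varphi_{vu}&\text{if }u\notin U,\\ \varphi_{vu}+\varphi_{uv}&\text{if }e\text{ is a tree edge},\\ \varphi_{vu}+(1+\kappa_e)\varphi_{uv}&\text{otherwise},\end{cases}$$

where $1+\kappa_e=\lambda_e/(s_uc_{uv})$. For edges of the third kind, put $y_e=\varphi_{uv}$.

Working from the leaves of the tree to the root, we recover every $\varphi_{vu}$ from the $y_e$ and the $z_e$ with $e\ne e_0$. The coefficients are integer combinations of $1$ and the $\kappa_e$. So these $a$ forms $(y,z)$ are linear coordinates. The change of coordinates from $\delta$ and its inverse have entries of valuation at least $-O(\Delta)$.

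Replace $F_{e_0}$ by $F=\sum_eF_e$. The equations become

$$F_e=\text{const}+z_e+\text{quadratic}\quad(e\ne e_0),\qquad F=\text{const}+\sum_e\kappa_ey_e+Q, \tag{4}$$

where $Q=\sum_{e=uv}\lambda_e\,\delta_u\cdot\delta_v$. All coefficients have valuation at least $-O(\Delta)$. On $\Sigma$, all these functions vanish modulo $t^{m-\Delta}$.

*Step 2: the quadratic form.* An oriented cycle in $U$ defines a circulation. It has $\varphi_{vu}=1$ and $\varphi_{uv}=-1$ along the cycle, and $\varphi=0$ elsewhere. The corresponding vector $\delta$ is supported on the cycle, where each $\delta_v$ has valuation $O(\Delta)$.

Let $\delta,\delta'$ come from $C_j,C_j'$, and let $e=uv$ be the edge joining these cycles, with $u\in C_j$. Then

$$Q(\delta+\delta')-Q(\delta)-Q(\delta')=\lambda_e\,\delta_u\cdot\delta'_v,\qquad x_v\cdot\delta_u=x_u\cdot\delta_v'=0.$$

Rescale $\delta_u$ and $\delta'_v$ to primitive vectors, and reduce modulo $t$. Then $x_u$ and $\delta_u$ span $x_v^\perp$. The vector $\delta'_v$ annihilates $x_u$ and is not proportional to $x_v$, so it does not annihilate $\delta_u$. Hence $\lambda_e\,\delta_u\cdot\delta_v'$ has valuation $O(\Delta)$.

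It follows that one of $\delta$, $\delta'$, $\delta+\delta'$, say $\zeta_j$, satisfies

$$a_j:=\operatorname{val}Q(\zeta_j)=O(\Delta).$$

By Definition 4.3, the vectors $\zeta_1,\zeta_2,\zeta_3$ are pairwise orthogonal for $Q$.

Let $\tau=\min_e\operatorname{val}\kappa_e$. Let $\tilde\zeta_j$ be the vector with $z=0$ and the same $y$-coordinates as $\zeta_j$. By Step 1, the $\varphi$-coordinates of $\tilde\zeta_j-\zeta_j$ have valuation at least $\tau$.

*Step 3: the case $d=0$.* Let $Z$ be the scheme over $\mathbb C$ defined by the $N$ incidences modulo $t$, on the open set where each vertex of $U$ has distinct neighbors. Apply Steps 1 and 2 at a point of $Z$, using constant coordinates.

If some $\kappa_e\ne0$, then (4) shows that $Z$ is smooth there, of dimension $a-N$. Otherwise $Z$ is a hypersurface in the smooth germ defined by the $F_e$ with $e\ne e_0$. Its equation has quadratic part $Q|_{z=0}$, of rank at least $3$. Such a germ is the total space of a deformation of the $A_1$ surface singularity over a smooth base, so it is rational [El]. Both assertions now follow from Theorem 4.1 and Lemma 4.2.

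*Step 4: the case $d\ge1$.* Let $\rho$ be a sufficiently large absolute integer multiple of $\Delta$. We may assume $m>10\rho$. After renumbering, we may also assume $a_1\equiv a_2\pmod 2$.

The $y$-coordinates of $\zeta_1,\zeta_2$ are independent constant vectors. Make a $\mathbb C$-linear change of the $y$-coordinates so that $\tilde\zeta_1,\tilde\zeta_2$ are the first two basis vectors. Substitute

$$y_1=t^{4\rho}y_1',\qquad y_2=t^{4\rho+(a_1-a_2)/2}y_2',$$

and write every other coordinate as $t^{6\rho}$ times a new one. As the new coordinates range over $\mathfrak o$, the vector $\delta$ ranges over a lattice between $t^{7\rho}\mathfrak o^a$ and $\mathfrak o^a$.

Every quadratic coefficient in (4) now has valuation at least $8\rho-O(\Delta)$. So $t^{-6\rho}F_e$ reduces to $z_e'$ for $e\neq e_0$. For $F$ there are two cases.

- If $\tau\le\rho$, some linear coefficient has valuation at most $7\rho$, so the linear part dominates.
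- If $\tau>\rho$, Step 2 shows that the quadratic part is $t^{8\rho+a_1}$ times an integral form whose reduction is $b_1(y_1')^2+b_2(y_2')^2$, with $b_1b_2\ne0$.

In either case, divide $F$ by a suitable $t^s$ with $s\le9\rho$. Its reduction is a nonzero linear form in $y'$, or the binary quadratic form above plus a linear form in $y'$. The scheme defined by the reduced system is therefore smooth, or is a union of two hyperplanes in the subspace $z'=0$. Its $\mathfrak o_k$-points have dimension $(a-N)k$ for every $k$.

On $\Sigma$, the rescaled equations hold modulo $t^{m-10\rho}$. By Lemma 4.2, the elements of $\Sigma$ congruent to the chosen one modulo $t^{7\rho}$ have dimension at most $am-N(m-10\rho)$. The congruence classes modulo $t^{7\rho}$ form a space of dimension $7\rho a$. Hence

$$\dim\Sigma\le(a-N)m+10\rho N+7\rho a=(a-N)m+O(|U|^2d).\qquad∎$$

### 4.3. Proofs of the main results

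*Proof of Proposition 2.2.* Partition $X(\mathfrak o_m)$ into finitely many strata according to the function $\nu$. Fix a nonempty stratum $X_\nu$.

For $1\le j\le m$, join two vertices $u,u'$ if they are at distance $2$ in $G$ and $\nu(u,u')\ge j$. Call the components with at least two vertices *$j$-clusters*. All members of a $j$-cluster agree modulo $t^j$.

These are clusters in the sense of Definition 3.1. Indeed, stability allows at most $(n+1)/3$ coincident points. Any $k$ lines of $S$ contain at least $k$ points, so stability also allows at most $2(n+1)/3$ coincident lines.

Let $\mu(v)$ be the number of $j$ for which $v$ lies in a $j$-cluster. Put

$$M=\sum_v\mu(v)=\sum_{j,\Pi}|\Pi|,$$

where the last sum runs over all $j$ and all $j$-clusters $\Pi$. At most $(\log n)^3$ vertices have $\mu(v)>M/(\log n)^3$. By Lemma 4.4, there is an anchor $U$ of logarithmic size with

$$d:=\max_{v\in U^+}\mu(v)\le M/(\log n)^3.$$

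By Proposition 3.2 and linearity of expectation, some construction order satisfies

$$\sum_{j,\Pi}g(\Pi)\ge cM-10C|U|d. \tag{5}$$

Choose the $x_v$ for $v\notin U$ in this order. Let $b(v)$ be the number of $j$ for which $v$ belongs to a $j$-cluster and is not its first member. Then $x_v$ is prescribed modulo $t^{b(v)}$. So if $i(v)\le1$, the choices for $x_v$ have dimension at most $(2-i(v))(m-b(v))$.

If $i(v)=2$, let $u,u'$ be the earlier neighbors. In suitable coordinates they are $(1,0,0)$ and $(1,t^{\nu(u,u')},0)$. The choices for $x_v$ therefore have dimension at most $\nu(u,u')$. This is the number of $j$ for which $u,u'$ lie in the same $j$-cluster.

Adding these bounds, the choices outside $U$ have dimension at most

$$m\sum_{v\notin U}(2-i(v))-\sum_{j,\Pi}g(\Pi).$$

In the notation of Proposition 4.5,

$$\sum_{v\notin U}(2-i(v))=(4n-a)-(3n-N)=n-(a-N).$$

That proposition and (5) now give

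$$\dim X_\nu\le nm-cM+O_h(|U|^2d)\le nm-cM/2, \tag{6}$$

because $|U|^2d=O_h(M/\log n)$.

Suppose $M=0$. Then the neighbors of each vertex are distinct modulo $t$. The construction order shows that the equations not involving $U$ have independent differentials. So if the full Jacobian has rank less than $3n$ modulo $t$, the Jacobian in Proposition 4.5 has rank less than $N$. By the last assertion of that proposition, this part of $X_\nu$ has dimension less than $nm$.

The scheme $X$ is cut out by $3n$ equations in a smooth variety of dimension $4n$. Taking $m=1$ in (6) shows that it is a local complete intersection of pure dimension $n$, and that the locus $M>0$ has smaller dimension. For every $m$, we have shown that the jets over its singular locus have dimension less than $nm$. Theorem 4.1 completes the proof. ∎

By Section 2, this proves Theorem 1.5.

*Proof of Theorem 1.3.* Take a uniformly random simple cubic bipartite graph on two labeled sets of size $n$. Fix $r$. With probability tending to $1$, the graph is $r$-tangle-free and its second eigenvalue is at most $2\sqrt2+o(1)$ [BDH]. Since $(3-2\sqrt2)/2>1/12$, it is then a $\frac1{12}$-expander.

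The probability of having no $4$-cycle tends to a positive limit [MWW]. So the same conclusions hold after conditioning on that event. Each configuration on $[n]$ corresponds to exactly $n!$ graphs without $4$-cycles. Now apply Theorem 1.5. ∎

*Proof of Corollary 1.6.* Part (1) is contained in Theorem 1.5. A resolution of $W$ has geometric genus $1$, which gives (2).

For (3), suppose the count is a polynomial in $q$ for $q\equiv1\pmod k$. Apply Katz's theorem [Kat] over $\mathbb Z[e^{2\pi i/k},1/k]$. It shows that the Hodge–Deligne polynomial $E(\mathcal R(S);u,v)$ is a polynomial in $uv$. But varieties of dimension less than $n-8$ contribute no term $u^{n-8}$. The coefficient of this term therefore equals that of a resolution of $W$, which is $\pm1$. This is a contradiction. ∎

### 4.4. Configurations with small cuts

We now allow $S$ to be any $n_3$-configuration.

**Proposition 4.6.** *Partition the vertices of $G$ into sets $A$ and $B$, each containing four points of which no three form a line. Let $e_1$ count the edges from points of $A$ to lines of $B$, and let $e_2$ count those from lines of $A$ to points of $B$. If $e_1+2e_2\le7$, then every component of $\mathcal R(S)$ is uniruled.*

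*Proof.* Start with a strong realization. Keep $B$ fixed, and move $A$ by $1+s\xi$, where $\xi\in\mathfrak{sl}_3$.

An incidence $p\in\ell$ of the first kind persists if $x_\ell\cdot\xi x_p=0$. The matrix $(1+s\xi)^{-1}$ is a polynomial of degree at most $2$ in $\xi$. So an incidence of the second kind persists if $x_\ell\cdot\xi x_p=x_\ell\cdot\xi^2x_p=0$.

These are at most seven homogeneous equations on $\mathbb P(\mathfrak{sl}_3)=\mathbb P^7$, so they have a solution. We obtain a rational curve in $\mathcal R(S)$ through the given point. It is nonconstant because it fixes one projective frame and moves another. ∎

**Example 4.7.** Delete two points not on a common line from a large configuration. Attach their six lines to the six points of a new complete quadrilateral. This gives a cut with $(e_1,e_2)=(6,0)$, and it lowers the expansion by at most a bounded factor. So expansion alone does not imply the conclusion of Theorem 1.5.

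Next, take two Levi graphs of large girth, and exchange the line ends of one edge from each. The result is connected, has large girth, and has a cut with $(e_1,e_2)=(1,1)$. So tangle-freeness alone does not suffice either.

## 5. Questions for future research

Theorem 1.5 is a sufficient condition, and it applies only for large $n$. It does not classify all $n_3$-configurations.

**Question 5.1** (an exact criterion). Let $S$ be connected, with $n$ sufficiently large. Are the cuts of Proposition 4.6 the only obstruction to $\mathcal R(S)$ being birational to a Calabi–Yau variety?

**Question 5.2** (birational types). How many birational classes occur among the varieties $W(S)$ of a given dimension? Can a typical $S$ be recovered from $W(S)$, up to duality?

**Question 5.3** (arithmetic). Sink's K3 surfaces have Picard number $20$. How large is the transcendental part of the middle cohomology of a resolution of $W(S)$ for a typical $S$?

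**Question 5.4** (higher dimension). The same degree count applies to $n$ points and $n$ hyperplanes in $\mathbb P^k$, each having $k+1$ incidences. Does Theorem 1.3 extend to this setting?

## 6. Appendix

Here we construct anchors.

*Proof of Lemma 4.4.* Put $T=2\lceil\gamma^{-1}\log(4n)\rceil$. By (2), all entries of $P^s$ lie between $1/(4n)$ and $3/(4n)$ when $s\ge T/2$.

A *bridge* from $a$ to $b$ is a lazy walk of $T$ steps from $a$, conditioned to end at $b$. For $s\le T/2$, it is at $v$ at time $s$ with probability

$$\frac{P^s(a,v)\,P^{T-s}(v,b)}{P^T(a,b)}\le3P^s(a,v).$$

The symmetric bound holds for its second half. Combining this with (2) gives two estimates.

**(a)** If $v$ is at distance at least $k$ from both ends, the bridge visits $v$ with probability

$$O_h\big(T/n+(1-\gamma)^k\big).$$

**(b)** Suppose the ends of one bridge are at distance at least $k$ from the ends of an independent bridge. The two come within distance $1$ of each other with probability

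$$O\Big(T^2/n+\sum_{s\ge k}s(1-\gamma)^s\Big).$$

For (b), note that $P(v,v')\ge1/6$ whenever $v,v'$ are within distance $1$. So the sum of $P^s(a,v)P^{s'}(a',v')$ over such pairs is at most $6P^{s+s'+1}(a,a')$. This vanishes if $s+s'+1<k$. Summing over $s,s'$ and the four pairs of ends gives (b).

Fix $k$ large in terms of $h$. We may assume $r\ge100k$. Let $Z'$ be any set of at most $2(\log n)^4$ vertices. We first find one pair of cycles avoiding $Z'$.

By counting, some vertex is at distance more than $\frac12\log_2n$ from $Z'$. Take a second vertex at distance $20k$ from it. By tangle-freeness, at least one of these two vertices, say $p$, has a ball of radius $4k$ that is a tree.

Let $p'$ be a neighbor of $p$. Choose a path $I$ of length $2k$ centered at $p$ and avoiding $p'$. Choose a path $I'$ of length $2k$ centered at $p'$ and avoiding $p$. Both paths are at distance at least $\frac14\log_2n$ from $Z'$.

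Join the ends of $I$ by a bridge, and the ends of $I'$ by an independent bridge. By (a) and (b), the following all hold with positive probability:

- both bridges avoid $Z'$;
- the bridges stay at distance at least $2$ from each other;
- the first stays at distance at least $2$ from $I'$, and the second from $I$.

For the last condition, we apply (a) to $O(k)$ vertices, all at distance at least $k$ from the relevant ends.

The first bridge avoids $p$, so its union with $I$ contains a cycle through $p$. In the same way we obtain a cycle through $p'$. These cycles are disjoint, have length $O_h(\log n)$, and are joined only by the edge $pp'$.

Carry out this construction three times. Each time, let $Z'$ consist of $Z$, the cycles already found, and their neighbors. The three vertices $p$ are at distance at least $\frac14\log_2n$ from $Z$ and from each other. By (a), they can be connected by two further bridges avoiding $Z$. The union of these two bridges and the six cycles is the required anchor. ∎

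## References

[AA] A. Aizenbud and N. Avni, *Representation growth and rational singularities of the moduli space of local systems*, Invent. Math. 204 (2016).

[BDH] G. Brito, I. Dumitriu and K. D. Harris, *Spectral gap in random bipartite biregular graphs and applications*, Combin. Probab. Comput. 31 (2022).

[El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).

[Gr] B. Grünbaum, *Configurations of Points and Lines*, American Mathematical Society, 2009.

[HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).

[HLW] S. Hoory, N. Linial and A. Wigderson, *Expander graphs and their applications*, Bull. Amer. Math. Soc. 43 (2006).

[IKK+] K. Isham, N. Kaplan, S. Kimport, R. Lawrence, L. Peilen and M. Weinreich, *Configurations of 10 points and their incidence varieties*, arXiv:2507.09829.

[Kap] G. Kapon, *Singularity properties of graph varieties*, arXiv:1905.05847.

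[Kat] N. Katz, appendix to T. Hausel and F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, Invent. Math. 174 (2008).

[KM] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

[Mu] M. Mustață, *Jet schemes of locally complete intersection canonical singularities*, Invent. Math. 145 (2001).

[MWW] B. McKay, N. Wormald and B. Wysocka, *Short cycles in random regular graphs*, Electron. J. Combin. 11 (2004), R66.

[Ro] B. Roy, *Sparse point-line incidence systems: realizability, universality, and nilpotence*, arXiv:2612.08355.

[Si] E. Sink, *Line configurations and K3 surfaces*, arXiv:2312.07542.

[Te] C. Teleman, *The quantization conjecture revisited*, Ann. of Math. 152 (2000).

[To] E. Tolosa-Villarreal, *Normality, factoriality and strong F-regularity of Lovász–Saks–Schrijver rings*, J. Commut. Algebra 17 (2025).
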